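\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=4cm,bottom=4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\dif}{\mathrm d}
\newcommand{\gn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

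\title[Superexponential dissipation of all solutions]{Superexponential
Dissipation of All Solutions to Advection--Diffusion Equations with Smooth
Incompressible Drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the advection--diffusion equation
\[
\partial_t\rho+v\cdot\nabla\rho=\kappa\Delta\rho,\qquad \dv v=0,
\]
on $\T^d$, $d\geq2$. The Batchelor scale conjecture predicts that a drift with
bounded gradient cannot dissipate a solution faster than exponentially. The
counterexamples known to us concern one particular solution, and in two
dimensions their drift is merely bounded.

We prove two main results. First, for every small $\kappa>0$ there is a drift,
with all space-time derivatives bounded uniformly in time, for which
\emph{every} mean-zero solution decays superexponentially, uniformly in the
initial datum. This holds already on $\T^2$. One drift can serve countably many
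diffusivities, and it can be chosen stationary and ergodic. Second, for any
fixed bounded drift, such decay is possible only for a Lebesgue-null set of
diffusivities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A substance that is stirred by an incompressible flow and also diffuses is
described by
\begin{equation}\label{eq:ade}
\partial_t\rho+v\cdot\nabla\rho=\kappa\Delta\rho,\qquad \dv v=0,
\end{equation}
on $\T^d=(\R/2\pi\Z)^d$, where $\kappa>0$. This is also the Fokker--Planck
equation of the diffusion
\begin{equation}\label{eq:sde}
\dif X_t=v(t,X_t)\,\dif t+\sqrt{2\kappa}\,\dif W_t .
\end{equation}
Let $\cH$ be the space of real mean-zero functions in $L^2(\T^d)$, with norm
$\|\cdot\|$, and let $S_v^\kappa(t):\cH\to\cH$ be the solution operator of
\eqref{eq:ade} from time $0$ to time $t$. The energy identity gives
$\|S_v^\kappa(t)\|\leq e^{-\kappa t}$. Stirring creates small scales and can
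improve this rate considerably; see for instance \cite{CKRZ08}.

A basic question is whether the improvement has a limit. According to Batchelor
\cite{Bat59}, stretching and diffusion balance at the length
$(\kappa/\|\nabla v\|_{L^\infty})^{1/2}$, and the scalar does not become finer
than that. Miles and Doering \cite{MD18} found numerical evidence for this
picture, even for flows optimized for mixing. The resulting \emph{Batchelor
scale conjecture} asserts that the filamentation length of a solution stays
bounded below, so that its decay is at most exponential. The general lower bound
is much weaker: by an argument of Poon \cite{Poo96}, non-zero solutions decay at
most double exponentially. Exponential lower bounds are known for certain random
flows, among them solutions of the stochastic Navier--Stokes equations
\cite{HPRY24}.

Rowan \cite{Row25} showed that particular solutions can decay
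superexponentially. His drifts belong to $L^\infty_{t,x}$ on $\T^2$, to
$L^\infty_tW^{1,\infty}_x$ on $\T^3$, and to $L^\infty_tC^\infty_x$ on $\T^4$,
and each is tailored to one initial datum. To our knowledge, two questions have
remained open.
\begin{enumerate}
\item[(Q1)] Does the conjecture hold on $\T^2$ for Lipschitz drifts, or at least
for smooth drifts?
\item[(Q2)] In a given dimension, does every regular drift admit \emph{some}
solution that decays at most exponentially? More generally, must the top
Lyapunov exponent of \eqref{eq:ade} be finite?
\end{enumerate}
We answer both questions in the negative.

\subsection{Main results on the torus}

For a smooth time-dependent vector field we set
\[
\gn{v}:=\sup_{\alpha}\frac{\|\partial^\alpha v\|_{L^\infty}}{(|\alpha|!)^3},
\]
where $\alpha$ runs over all multi-indices in space \emph{and} time. A bound on
$\gn v$ controls every derivative of $v$ uniformly in time.

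\subsubsection{Superexponential dissipation of all solutions}

\begin{theorem}\label{thm:main}
There is $\kappa_0>0$ with the following property. Let $d\geq2$ and let
$\cK\subset(0,\kappa_0]$ be countable. Then there is a divergence-free
$v\in C^\infty([0,\infty)\times\T^d;\R^d)$, vanishing near $t=0$, with
$\gn v\leq1$ and
\begin{equation}\label{eq:main}
\lim_{t\to\infty}\frac1t\log\|S_v^\kappa(t)\|_{\cH\to\cH}=-\infty
\qquad\text{for every }\kappa\in\cK .
\end{equation}
\end{theorem}

Part of the proof uses compactness, and it gives no explicit rate in
\eqref{eq:main}. In this one respect the two- and three-dimensional examples of
\cite{Row25}, which have explicit rates, are more precise.

\subsubsection{Periodic and stationary drifts}
Recurrence of the drift in time does not restore a speed limit.

\begin{theorem}\label{thm:erg}
Let $d$, $\kappa_0$ and $\cK$ be as in Theorem~\ref{thm:main}.
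\begin{enumerate}
\item For all $\kappa\in(0,\kappa_0]$ and $R>0$ there are a time-periodic
divergence-free drift $v$ with $\gn v\leq1$ and a constant $C$ such that
$\|S_v^\kappa(t)\|\leq Ce^{-Rt}$ for $t\geq0$.
\item There is a random divergence-free drift, stationary and ergodic in time,
which almost surely satisfies $\gn v\leq1$ and \eqref{eq:main}.
\end{enumerate}
\end{theorem}

\subsubsection{The set of diffusivities}
The set $\cK$ may be dense in $(0,\kappa_0]$. The next result shows that it can
be neither unbounded nor of positive measure.

\begin{theorem}\label{thm:lower}
Let $v$ be divergence-free with
$V:=\|v\|_{L^\infty([0,\infty)\times\T^d)}<\infty$, and let $\rho_0=\cos x_1$.
\begin{enumerate}
\item If $\kappa\geq2V$, then
$\|S_v^\kappa(t)\rho_0\|\geq e^{-3\kappa t/2}\|\rho_0\|$ for all $t\geq0$.
\item For Lebesgue-almost every $\kappa>0$ we have
$\limsup_{t\to\infty}\frac1t\log\|S_v^\kappa(t)\rho_0\|>-\infty$.
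\end{enumerate}
\end{theorem}

\subsection{Related literature and main new ideas}

Question (Q2) asks for one drift that acts in a prescribed way on infinitely
many densities. We take the scheme for doing this from L\"u \cite{Lu26}, who
constructs a rough drift for which a nonlinear Fokker--Planck equation has
infinitely many solutions. At each stage of his iteration only finitely many of
the equations are corrected. The others are left alone because their errors are
already small enough, and the number of corrected equations grows with the
stage. In our setting the equations are indexed by the Fourier modes of the
initial datum and by the elements of $\cK$. Diffusion makes the tail small, and
the $L^2$-contraction property ensures that correcting one solution does not
undo the work done on the previous ones.

The correction in \cite{Lu26} is made by convex integration, which is not
available for smooth drifts. We replace it by a control argument which shows
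that any single solution can be given any decay rate. The plan of moving a
solution through a sequence of modes, while cancelling the slower ones exactly,
is due in this context to Rowan \cite{Row25}. Raising one decay rate past
another and then exchanging the two modes by a tiny perturbation is a classical
device in counterexamples to unique continuation \cite{Pli63,Mes91}. For
frequency cascades driven by rough drifts see also \cite{CL26}.

Our single-solution argument has two new ingredients. The first is that
\eqref{eq:ade} is linearly controllable, on every finite-dimensional spectral
subspace, near each $x$-dependent eigenmode of a non-constant shear flow
$(U(y),1)$. This lets us follow a continuous branch of eigenmodes, or jump to a
more slowly decaying eigenmode, using arbitrarily small controls. The second is
an explicit branch of shears, bounded in an analytic norm independently of $n$,
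along which the decay rate of an eigenmode crosses the whole interval
$[n^2,(n+1)^2]$. Its eigenfunctions are modelled on the pseudomodes of
non-self-adjoint Schr\"odinger operators \cite{Dav99}. Repeating the two moves
raises the rate indefinitely.

Theorem~\ref{thm:lower} rests on subharmonicity in the complexified diffusivity,
in the spirit of Herman's lower bounds for Lyapunov exponents \cite{Her83}.

\section{Consequences of the main results}

In this section $v$ is the drift of Theorem~\ref{thm:main} and $\kappa\in\cK$.

\subsection{The Batchelor scale}
A solution with non-zero datum in $\cH$ never vanishes, by backward uniqueness
\cite{Poo96}. Its filamentation length is
$\ell(t):=\|\rho(t)\|_{\dot H^{-1}}/\|\rho(t)\|$.

\begin{corollary}
For every $\rho_0\in\cH\setminus\{0\}$ we have
$\frac1t\int_0^t\ell(s)^{-2}\,\dif s\to\infty$. In particular
$\liminf_{t\to\infty}\ell(t)=0$.
\end{corollary}

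\begin{proof}
With $g=(-\Delta)^{-1}\rho$, integration by parts gives
\[
\frac12\frac{\dif}{\dif t}\|\nabla g\|^2
=-\kappa\|\rho\|^2+\sum_{i,j}\int\partial_iv_j\,\partial_ig\,\partial_jg
\geq-\big(\kappa\ell^{-2}+C_d\big)\|\nabla g\|^2 .
\]
Divide by $\|\nabla g\|^2$ and integrate in time. Since
$\|\nabla g\|\leq\|\rho\|$, the claim follows from \eqref{eq:main}.
\end{proof}

\subsection{The associated diffusion}
Delay the drift by one unit of time, setting it to zero on $[0,1]$. The
transition density $p_t(x,\cdot)$ of \eqref{eq:sde} is then bounded in $L^2$ at
$t=1$, uniformly in $x$. Hence \eqref{eq:main} gives
\[
\lim_{t\to\infty}\frac1t\log\sup_{x\in\T^d}
\|p_t(x,\cdot)-(2\pi)^{-d}\|_{L^2}=-\infty .
\]
Thus a diffusion with bounded smooth drift can approach equilibrium
superexponentially in total variation, uniformly in its starting point.

\section{Notations and Preliminaries}\label{sec:pre}

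Unless stated otherwise we take $d=2$ and $\kappa=1$, with coordinates $(x,y)$.
We write $\nabla^\perp g=(-\partial_yg,\partial_xg)$ and
$\{\rho,\eta\}=\partial_x\rho\,\partial_y\eta-\partial_y\rho\,\partial_x\eta$.
Real operators are extended to complex functions without change of notation.

We fix a function $\chi$ of Gevrey class $2$ with $\chi=0$ on
$(-\infty,\frac13]$, $\chi=1$ on $[\frac23,\infty)$ and $\chi'>0$ on
$(\frac13,\frac23)$. On a compact time interval, every field of Gevrey class $2$
has finite norm $\gn\cdot$.

\begin{definition}
Let $b,b'$ be time-independent divergence-free fields. A \emph{path from $b$ to
$b'$} is a smooth divergence-free field $v$ on $[0,T_v]\times\T^d$, $T_v>0$,
which equals $b$ for $t$ near $0$ and $b'$ for $t$ near $T_v$. A \emph{pulse} is
a path from $0$ to $0$. A path is \emph{$K$-admissible} if $\gn v\leq K$. We
write $S_v:=S_v^1(T_v)$.
\end{definition}

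A concatenation of $K$-admissible paths with matching ends is $K$-admissible.

\subsection{Some technical tools}
We use the following standard facts; see \cite{Hen81,Kat95}.

\begin{enumerate}
\item[(S1)] The operator $S_v$ is a compact contraction on $\cH$. On a fixed
time interval, $v\mapsto S_v$ is continuously differentiable from the bounded
divergence-free fields, with the supremum norm, to the bounded operators. This
follows from Duhamel's formula and $\|e^{t\Delta}\dv\|\leq Ct^{-1/2}$. If $b$ is
time-independent and $H=-\Delta+b\cdot\nabla$, then on the interval $[0,1]$
\begin{equation}\label{eq:der}
\frac{\dif}{\dif p}\Big|_{p=0}S_{b+pw}\theta
=-\int_0^1e^{-(1-t)H}\big(w(t)\cdot\nabla e^{-tH}\theta\big)\,\dif t .
\end{equation}
\item[(S2)] Let $b$ be real-analytic and suppose that $e^{-H}$ has no eigenvalue
of modulus $e^{-\Lambda}$. The Riesz projection $\Pi$ onto the part of its
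spectrum outside the circle of radius $e^{-\Lambda}$ is real and of finite rank,
and
\[
\|e^{-tH}(1-\Pi)\|\leq Ce^{-\Lambda t}.
\]
The ranges of $\Pi$ and $\Pi^*$ are spanned by generalized eigenfunctions of $H$
and $H^*$, respectively, which are real-analytic. Under small perturbations of
$b$ in the supremum norm, the hypothesis on $\Lambda$ persists and $\Pi$ varies
continuously in norm.
\end{enumerate}

Our small controls lie in the real vector space $\cW$ of pulses on $[0,1]$
spanned by $\chi'(t)\,t^j\,\nabla^\perp g$, where $j\geq0$ and $g$ is a real
trigonometric polynomial.

\begin{lemma}\label{lem:bracket}
Let $\rho,\eta$ be smooth on $(0,1)\times\T^2$. If
$\int_0^1\!\int(w\cdot\nabla\rho)\,\eta=0$ for all $w\in\cW$, then
$\{\rho,\eta\}=0$ on $(\frac13,\frac23)\times\T^2$.
\end{lemma}

\begin{proof}
We have $\int(\nabla^\perp g\cdot\nabla\rho)\,\eta=\int g\,\{\rho,\eta\}$, and
the functions $t^jg$ span a dense subspace of $C([0,1]\times\T^2)$.
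\end{proof}

\section{One drift for all initial data}

\subsection{The iteration procedure}
The iteration is built on the following statement about one solution. It is
proved in Section~\ref{sec:single}.

\begin{proposition}\label{prop:single}
Let $d=2$. There is $K\geq1$ such that for all $R>0$ and $\theta\in\cH$ there is
a $K$-admissible pulse $v$ with $\|S_v\theta\|<e^{-RT_v}$.
\end{proposition}

What matters is that $K$ depends on neither $R$ nor $\theta$. We now correct
finitely many solutions in turn and leave the rest to diffusion.

\begin{proposition}\label{prop:block}
Let $K$ be as above and $d\geq2$. For every $R>0$ there is a $K$-admissible
pulse $v$ on $\T^d$ with $T_v\geq1$ and
$\|S_v\|_{\cH\to\cH}\leq e^{-RT_v}$.
\end{proposition}

\begin{proof}
We may assume $R\geq1$. In Steps 1 and 2 we take $d=2$.

\emph{Step 1: a finite family of pulses.} Let $R'>0$. Since $S_v$ is compact,
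the set $\{\theta:\|S_v\theta\|<e^{-R'T_v}\}$ is relatively weakly open in the
closed unit ball of $\cH$. By Proposition~\ref{prop:single}, these sets cover
the ball as $v$ runs over the $K$-admissible pulses. The ball is weakly compact,
so finitely many pulses suffice. Let $T_*=T_*(R')$ be the longest of their
durations. By homogeneity, for each $\theta\in\cH$ one of them satisfies
$\|S_v\theta\|\leq e^{-R'T_v}\|\theta\|$.

We apply this repeatedly, each time to the current state. For all
$\theta\in\cH$ and $L'>0$ we obtain a $K$-admissible pulse $v$ with
\begin{equation}\label{eq:uniform}
L'\leq T_v\leq L'+T_*,\qquad \|S_v\theta\|\leq e^{-R'L'}\|\theta\| .
\end{equation}

\emph{Step 2: the first $N$ modes and the tail.} Let $e_1,\dots,e_N$ be an
orthonormal basis of the subspace of $\cH$ with frequencies $|k|^2<4R$. Put
$R'=4NR$ and take $L\geq\max\{1,NT_*(R')\}$.

We start with the zero drift on $[0,L]$. This reduces the norm of every datum
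orthogonal to $e_1,\dots,e_N$ by the factor $e^{-4RL}$ at least. Then, for
$i=1,\dots,N$ in turn, we append the pulse \eqref{eq:uniform} with $L'=L/N$,
where $\theta$ is the current state of the solution that started from $e_i$.
This reduces the $i$-th solution by the factor $e^{-4RL}$ at least. All the
solution operators are contractions, so no gain is lost later. The resulting
pulse satisfies
\[
L\leq T_v\leq 2L+NT_*\leq3L,\qquad \|S_v\|\leq(\sqrt N+1)\,e^{-4RL}.
\]
For large $L$ the last bound is at most $e^{-3RL}\leq e^{-RT_v}$.

\emph{Step 3: higher dimensions.} Take a two-dimensional pulse of duration
$T\geq1$ and rate $R_1=(d-1)R+\log(d-1)$. Let it act in the variables
$(x_i,x_{i+1})$, and let $E_i$ be the average over these two variables. Its
solution operator on $L^2(\T^d)$ is the tensor product of the two-dimensional
one with the heat flow in the other variables. It therefore differs from
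$E_ie^{T\Delta}$ by at most $e^{-R_1T}$ in norm.

We concatenate these pulses for $i=1,\dots,d-1$. The contractions
$E_ie^{T\Delta}$ commute, and their product vanishes on $\cH$. Hence the
solution operator of the concatenation has norm at most
$(d-1)e^{-R_1T}\leq e^{-R(d-1)T}$ on $\cH$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:erg}}
Set $\kappa_0=1/K$. If $\rho$ solves \eqref{eq:ade} with diffusivity $1$ and
drift $v$, then $\rho(\kappa t)$ solves it with diffusivity $\kappa$ and drift
$\kappa v(\kappa t)$. For $\kappa\leq\kappa_0$ this rescaling turns
$K$-admissible pulses into $1$-admissible ones. By
Proposition~\ref{prop:block}, for all $\kappa\leq\kappa_0$ and $R>0$ there is
thus a $1$-admissible pulse with
\begin{equation}\label{eq:scaled}
T_v\geq1,\qquad\|S_v^\kappa(T_v)\|\leq e^{-RT_v}.
\end{equation}
Its periodic extension proves Theorem~\ref{thm:erg}(1).

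Write $\cK=\{\kappa_1,\kappa_2,\dots\}$, with repetitions if $\cK$ is finite.
At stage $q$ we treat only $\kappa_1,\dots,\kappa_q$. For each $i\leq q$ take
the pulse \eqref{eq:scaled} with $\kappa=\kappa_i$ and $R=2q^2$. Let $L$ be the
longest of the $q$ durations, and repeat each pulse until its total duration
lies in $[L,2L]$. Concatenating the $q$ results gives a $1$-admissible pulse
$B_q$ of duration $T_q\in[1,2qL]$ with
\begin{equation}\label{eq:Bq}
\|S_{B_q}^{\kappa_i}(T_q)\|\leq e^{-2q^2L}\leq e^{-qT_q},\qquad i\leq q .
\end{equation}

Let $v$ consist of $r_1$ copies of $B_1$, followed by $r_2$ copies of $B_2$, and
so on. Put $t_0=0$ and $t_q=t_{q-1}+r_qT_q$, and choose $r_q$ inductively so
that $r_qT_q\geq\max\{t_{q-1},T_{q+1}\}$. For $t\in[t_q,t_{q+1}]$, let $\sigma$
be the total duration of the copies of $B_q$ and $B_{q+1}$ completed by time
$t$. Then $\sigma\geq r_qT_q$, and so
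$t\leq t_{q-1}+\sigma+T_{q+1}\leq3\sigma$. From \eqref{eq:Bq} we obtain
\[
\|S_v^{\kappa_i}(t)\|\leq e^{-qt/3},\qquad t\in[t_q,t_{q+1}],\quad i\leq q .
\]
This proves Theorem~\ref{thm:main}.

For Theorem~\ref{thm:erg}(2), let $(\omega_j)_{j\in\Z}$ be independent and
identically distributed, with $\mathbb P(\omega_0=q)$ proportional to
$q^{-2}T_q^{-1}$. Then
\[
\mathbb E\,T_{\omega_0}<\infty,\qquad
\mathbb E\big[\omega_0T_{\omega_0}\mathbf 1_{\omega_0\geq i}\big]=\infty
\quad\text{for every }i .
\]
The suspension flow over this Bernoulli shift with roof function $T_{\omega_0}$
preserves a probability measure and is ergodic. Under that measure, the
concatenation of the pulses $B_{\omega_j}$ is a stationary ergodic drift. By the
strong law of large numbers, almost surely
\[
\frac1n\sum_{j=1}^nT_{\omega_j}\to\mathbb E\,T_{\omega_0},\qquad
\frac1n\sum_{j=1}^n\omega_jT_{\omega_j}\mathbf 1_{\omega_j\geq i}\to\infty .
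\]
Together with \eqref{eq:Bq} and the contraction property, this gives
\eqref{eq:main} for $\kappa_i$. \qed

\section{Proof of Proposition \ref{prop:single}}\label{sec:single}

\subsection{Choice of parameters}
For $r>0$, let $\mathcal A_r$ be the real Banach space of bounded
$2\pi$-periodic holomorphic functions on $\{|\im y|<r\}$ that are real on $\R$,
with the supremum norm $\|\cdot\|_r$. We take the absolute constants $r$ and $M$
from Lemma~\ref{lem:branch}, and set
\[
\cU:=\{U\in\mathcal A_r:\ \|U\|_r\leq M,\ U\text{ is not constant}\}.
\]
This set is path-connected. Indeed, given $U_0,U_1\in\cU$, choose $U_2\in\cU$
outside the span of $1,U_0,U_1$. The segments from $U_2$ to $U_0$ and to $U_1$
then lie in $\cU$.

For $U\in\mathcal A_r$ we write
\[
b_U:=(U(y),1),\qquad H_U:=-\Delta+U(y)\partial_x+\partial_y .
\]
A \emph{mode} of $H_U$ is an eigenfunction $\Phi=e^{ikx}\phi(y)$ with integer
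$k\geq1$. If $\lambda$ is its eigenvalue, then
\begin{equation}\label{eq:mode}
-\phi''+\phi'+ikU\phi=(\lambda-k^2)\phi ,
\end{equation}
and we call $\re\lambda$ the \emph{rate} of the mode.

By Cauchy's estimates we can fix $K_0\geq2$ such that
\begin{equation}\label{eq:K0}
\gn{(1-\chi(t))\,b+\chi(t)\,b'}\leq K_0-1
\end{equation}
whenever $b$ and $b'$ are among the fields $0$, $(0,\sin x)$ and $b_U$,
$U\in\cU$.

\subsection{Local control near a mode}

\begin{lemma}\label{lem:onto}
Let $U\in\cU$, let $\Phi=e^{ikx}\phi(y)$ be a mode of $H=H_U$, and let $\Pi$ be
a projection as in \textnormal{(S2)}. Then the linear map
\[
\cW\ni w\longmapsto\Pi\,\frac{\dif}{\dif p}\Big|_{p=0}S_{b_U+pw}\re\Phi
\]
is onto $\Pi\cH$.
\end{lemma}

\begin{proof}
Suppose not. By \eqref{eq:der} there is a non-zero real
$\eta^1\in\Ran\Pi^*$ such that
\[
\rho(t):=\re(e^{-\lambda t}\Phi),\qquad \eta(t):=e^{-(1-t)H^*}\eta^1
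\]
satisfy the hypothesis of Lemma~\ref{lem:bracket}. Hence $\{\rho,\eta\}=0$ for
$t\in I:=(\frac13,\frac23)$.

The space $\Ran\Pi^*$ is finite-dimensional and invariant under translations in
$x$. Therefore $\eta(t)=\sum_{|j|\leq l}e^{ijx}\eta_j(t,y)$ for some $l\geq0$,
with coefficients that are real-analytic in $y$. The flow $e^{-tH^*}$ preserves
each frequency $j$ and is invertible on $\Ran\Pi^*$. Since $\eta$ is real, we
can choose $l$ so that $\eta_l(t,\cdot)\not\equiv0$ for all $t$. The coefficient
of $e^{i(k+l)x}$ in $\{\rho,\eta\}$ vanishes, which means that
\begin{equation}\label{eq:top}
k\,\phi\,\partial_y\eta_l=l\,\phi'\,\eta_l,\qquad t\in I .
\end{equation}
The function $\phi$ is real-analytic and has finitely many zeros. If $l=0$, then
\eqref{eq:top} shows that $\eta(t)$ is constant. This is impossible because
$\eta(t)\in\cH\setminus\{0\}$.

So $l\geq1$. The real-analytic solutions of the first-order equation
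\eqref{eq:top} form a space of dimension at most one. Thus
$\eta_l(t,y)=c(t)\psi(y)$ on $I$, with $c(t)\neq0$. Since
$\partial_t\eta=H^*\eta$, the function $\psi$ is an eigenfunction of
$-\partial_y^2-\partial_y-ilU$.

Put $\beta=l/k$ and $z=\phi'/\phi$. By \eqref{eq:top} we have
$\psi'/\psi=\beta z$ outside a finite set. There, the equations for $\phi$ and
$\psi$ become
\[
-z'-z^2+z+ikU=c_1,\qquad -z'-\beta z^2-z-ikU=c_2,
\]
with complex constants $c_1,c_2$. Their difference and their sum are
\begin{align}
(\beta-1)z^2+2z&=c_1-c_2-2ikU,\label{eq:alg}\\
2z'&=-(1+\beta)z^2-c_1-c_2 .\label{eq:ode}
\end{align}
By \eqref{eq:alg}, $z$ is bounded. Hence $\phi$ has no zeros, and $z$ is a
smooth periodic solution of the autonomous equation \eqref{eq:ode}.

If $z$ were not constant, its image would be a Jordan curve in $\mathbb C$. As
$U$ is real, \eqref{eq:alg} shows that the harmonic polynomial
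$\re\big((\beta-1)\zeta^2+2\zeta\big)$ would be constant on that curve. This
polynomial is not constant, so the maximum principle is violated. Thus $z$ is
constant. Then $U$ is constant by \eqref{eq:alg}, which contradicts $U\in\cU$.
\end{proof}

\begin{lemma}\label{lem:steer}
Let $U\in\cU$, let $\Phi$ be a mode of $H_U$ with eigenvalue $\lambda$, and let
$\Lambda>0$. There is $\delta>0$ with the following property. Suppose that
$U_1,U_2\in\cU$ and $\theta,\xi\in\cH$ satisfy
\[
\|U_1-U\|_r,\quad\|U_2-U\|_r,\quad\|\theta-\re\Phi\|,\quad
\|\xi-\re(e^{-\lambda}\Phi)\|\ <\ \delta .
\]
Then there is a $K_0$-admissible path $v$ from $b_{U_1}$ to $b_{U_2}$ such that
\[
\|e^{-tH_{U_2}}(S_v\theta-\xi)\|=O(e^{-\Lambda t})\qquad\text{as }t\to\infty .
\]
\end{lemma}

\begin{proof}
After increasing $\Lambda$ we may assume that (S2) applies to $b_U$. Let
$\Pi_{U'}$ denote the corresponding projection for $U'$ near $U$. By
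Lemma~\ref{lem:onto}, there are $w_1,\dots,w_D\in\cW$ whose images form a basis
of $\Pi_U\cH$. For $p\in\R^D$ define, on the time interval $[0,1]$,
\[
v=(1-\chi)\,b_{U_1}+\chi\,b_{U_2}+\sum_{j=1}^Dp_jw_j,\qquad
F(p)=\Pi_U\Pi_{U_2}(S_v\theta-\xi)\in\Pi_U\cH .
\]
By (S1) and (S2), both $F$ and $D_pF$ are jointly continuous in $p$ and the
parameters $(U_1,U_2,\theta,\xi)$. At the parameter value
$(U,U,\re\Phi,\re(e^{-\lambda}\Phi))$ we have $F(0)=0$, and $D_pF(0)$ is
invertible.

For small $\delta$, the implicit function theorem gives a zero $p$ of $F$ with
$\gn{\sum_jp_jw_j}\leq1$. Then $v$ is $K_0$-admissible by \eqref{eq:K0}. We may
also assume that $\|\Pi_{U_2}-\Pi_U\|<1$, so that $\Pi_U$ is injective on
$\Ran\Pi_{U_2}$. Hence $\Pi_{U_2}(S_v\theta-\xi)=0$, and (S2) gives the claim.
\end{proof}

\subsection{Good states}
Fix $K\geq K_0$ and $R>0$. From now on, admissible means $K$-admissible. Let $b$
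be $0$ or $b_U$ with $U\in\cU$. We define $G(b)$ as the \emph{interior} in $\cH$
of the set
\[
\Big\{\theta\in\cH:\ \inf_v\,e^{RT_v}\|S_v\theta\|=0\Big\},
\]
where the infimum is taken over all admissible paths from $b$ to $0$. Two
properties follow directly from the definition.
\begin{enumerate}
\item[(G1)] $G(b)$ is invariant under multiplication by non-zero real numbers
and under translations in $x$. The set $G(0)$ is also invariant under exchanging
$x$ and $y$.
\item[(G2)] If $v$ is an admissible path from $b$ to $b'$ and
$S_v\theta\in G(b')$, then $\theta\in G(b)$.
\end{enumerate}

A mode $\Phi$ of $H_U$ is called \emph{good} if $\re\Phi\in G(b_U)$. Since
$k\geq1$, property (G1) then gives $\re(\zeta\Phi)\in G(b_U)$ for every complex
$\zeta\neq0$. This yields a third property.
\begin{enumerate}
\item[(G3)] Let $\Phi$ be a good mode of $H_U$ with eigenvalue $\lambda$, and
let $\zeta\neq0$. If
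$\|e^{-tH_U}(\theta-\re(\zeta\Phi))\|=o(e^{-t\re\lambda})$, then
$\theta\in G(b_U)$.
\end{enumerate}
Indeed, the distance from $e^{t\re\lambda}e^{-tH_U}\theta$ to the compact set
$\{\re(\zeta'\Phi):|\zeta'|=|\zeta|\}$ tends to zero. That set lies in the open
set $G(b_U)$. It remains to apply (G1) and (G2) with the constant path $b_U$.

\begin{lemma}\label{lem:good}
Let $U\in\cU$ and let $\Phi$ be a mode of $H_U$ with eigenvalue $\lambda$.
\begin{enumerate}
\item If $\re\lambda>R$, then $\Phi$ is good.
\item If $H_U$ has a good mode $\Psi$ of rate less than $\re\lambda$, then
$\Phi$ is good.
\item There is $\delta>0$, independent of $K$ and $R$, such that if $\Phi$ is
good, then $G(b_U)$ contains the open ball of radius $\delta$ around $\re\Phi$.
\item Let $s\mapsto(U_s,\Phi_s,\lambda_s)\in\cU\times L^2\times\mathbb C$ be
continuous on an interval, where $\Phi_s$ is a mode of $H_{U_s}$ with eigenvalue
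$\lambda_s$. If one $\Phi_s$ is good, then all of them are.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1)--(3) we use Lemma~\ref{lem:steer} with $U_1=U_2=U$ and
$\Lambda=\re\lambda+1$. The resulting $\delta$ does not depend on $K$ or $R$.

(1) Let $\|\theta-\re\Phi\|<\delta$ and $\xi=\re(e^{-\lambda}\Phi)$. Follow the
path of Lemma~\ref{lem:steer}, keep the drift $b_U$ for a time $t$, and switch
it off with $(1-\chi)b_U$. The total duration is $t+2$, and the final norm is
$O(e^{-t\re\lambda})$. Letting $t\to\infty$ shows that the infimum in the
definition of $G(b_U)$ vanishes for all such $\theta$.

(2) Take $\theta=\re\Phi$ and $\xi=\re(e^{-\lambda}\Phi)+\epsilon\re\Psi$ with
$\epsilon>0$ small. Under $e^{-tH_U}$, the difference
$S_v\theta-\epsilon\re\Psi$ is $O(e^{-t\re\lambda})$, so it decays faster than
$\Psi$. By (G3) we have $S_v\theta\in G(b_U)$, and (G2) applies.

(3) Let $\|\theta-\re\Phi\|<\delta$ and $\xi=\re(e^{-\lambda}\Phi)$. Then (G3)
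gives $S_v\theta\in G(b_U)$, and (G2) applies again.

(4) Fix $s$ and apply Lemma~\ref{lem:steer} to $(U_s,\Phi_s)$ with
$\Lambda=\re\lambda_s+1$. For $s_1,s_2$ close to $s$ we may take
\[
U_1=U_{s_1},\quad U_2=U_{s_2},\quad\theta=\re\Phi_{s_1},\quad
\xi=\re(e^{-\lambda_{s_2}}\Phi_{s_2}),
\]
and we have $\re\lambda_{s_2}<\Lambda$. If $\Phi_{s_2}$ is good, then
$\Phi_{s_1}$ is good by (G3) and (G2). The roles of $s_1$ and $s_2$ are
symmetric, so goodness is locally constant in $s$.
\end{proof}

\subsection{Raising the decay rate}
For $n\geq2M+1$ and $U\in\cU$, Lemma~\ref{lem:park} provides a mode
$\Phi_{n,U}=e^{ix}\phi_{n,U}(y)$ of $H_U$. It depends continuously on $U$, and
its rate lies within $M$ of $n^2+1$.

\begin{lemma}\label{lem:climb}
There is an absolute constant $n_1$ such that, for all $K\geq K_0$ and $R>0$,
the mode $\Phi_{n,U}$ is good for every $n\geq n_1$ and every $U\in\cU$.
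\end{lemma}

\begin{proof}
Let $n_1\geq2M+1$ be so large that Lemma~\ref{lem:branch} applies for all
$n\geq n_1$. Since $\cU$ is path-connected, Lemma~\ref{lem:good}(4) shows that
the goodness of $\Phi_{n,U}$ does not depend on $U$. We may therefore speak of
$n$ being good. By Lemma~\ref{lem:good}(1), all sufficiently large $n$ are good.
It suffices to prove that $n\geq n_1$ is good whenever $n+1$ is.

Let $(U_s,\Psi_s,\lambda_s)$, $s\in(0,1]$, be the branch that
Lemma~\ref{lem:branch} associates with $n$. For small $s>0$ we have
$\lambda_s>(n+1)^2+1+M$, so $\lambda_s$ exceeds the rate of the good mode
$\Phi_{n+1,U_s}$. Hence $\Psi_s$ is good by Lemma~\ref{lem:good}(2). By
Lemma~\ref{lem:good}(4), $\Psi_1$ is good as well. Its rate satisfies
$\lambda_1<n^2+1-M$, so it is less than the rate of $\Phi_{n,U_1}$. A second
application of Lemma~\ref{lem:good}(2) shows that $\Phi_{n,U_1}$ is good.
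\end{proof}

\subsection{Choice of $K$}
One fixed path of large amplitude takes us from $\cos x$ to the modes of
Lemma~\ref{lem:climb}.

\begin{lemma}\label{lem:entry}
There is $K\geq K_0$ such that $\cos x\in G(0)$ for every $R>0$.
\end{lemma}

\begin{proof}
Fix $U\in\cU$. Let $\Phi=e^{ix}\phi(y)$ be a non-zero multiple of
$\Phi_{n_1,U}$ with $|\phi|\leq1$, and let $\lambda$ be its eigenvalue. Let
$\delta$ be given by Lemma~\ref{lem:good}(3) for the mode $e^{-\lambda}\Phi$.

We can write $\phi=\frac12(e^{i\alpha_1}+e^{i\alpha_2})$ with bounded measurable
real functions $\alpha_1,\alpha_2$. Alternate between $\alpha_1$ and $\alpha_2$
on short intervals of equal length, and approximate the result in $L^2$ by real
trigonometric polynomials. This produces real trigonometric polynomials $f_j$
with $e^{if_j}\rightharpoonup\phi$ weakly in $L^2(\T)$. Since $e^{-H_U}$ is
compact, one of them, which we call $f$, satisfies
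\[
\big\|e^{-H_U}\cos(x+f(y))-\re(e^{-\lambda}\Phi)\big\|<\delta/2 .
\]

For $\tau>0$ consider the following path from $0$ to $b_U$:
\[
v^\tau(t)=\tau^{-1}\chi'(t/\tau)\,(-f(y),0)+\chi(t/\tau)\,b_U,\qquad
t\in[0,\tau].
\]
The function $\cos(x+\chi(t/\tau)f(y))$ solves \eqref{eq:ade} with drift
$v^\tau$, up to a source term that is bounded independently of $\tau$. By the
energy inequality,
\[
\|S_{v^\tau}\cos x-\cos(x+f(y))\|\leq C\tau .
\]
Fix $\tau$ with $C\tau<\delta/2$ and set $K=\max\{K_0,\gn{v^\tau}\}$. None of
these choices depends on $R$.

The path $v^\tau$, followed by the drift $b_U$ for one unit of time, is
admissible. It takes $\cos x$ to within $\delta$ of $\re(e^{-\lambda}\Phi)$. The
claim now follows from Lemma~\ref{lem:climb}, Lemma~\ref{lem:good}(3) and (G2).
\end{proof}

\subsection{Arbitrary initial data}
Take $K$ from Lemma~\ref{lem:entry} and let $R>0$. We show that every
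$\theta\in\cH\setminus\{0\}$ belongs to $G(0)$. This implies
Proposition~\ref{prop:single}, the case $\theta=0$ being trivial. By (G1) we may
assume that $\partial_y\theta\neq0$ as a distribution.

\emph{Step 1: creating the mode $e^{ix}$.} For $w\in\cW$, formula
\eqref{eq:der} gives
\[
\frac{\dif}{\dif p}\Big|_{p=0}\int e^{-ix}S_{pw}\theta
=-\int_0^1\!\!\int\big(w\cdot\nabla e^{t\Delta}\theta\big)\,e^{-(1-t)}e^{-ix}.
\]
If this vanished for all $w$, Lemma~\ref{lem:bracket} would give
$\partial_ye^{t\Delta}\theta=0$ for $t\in(\frac13,\frac23)$, and hence
$\partial_y\theta=0$. So there are $w\in\cW$ and a small $p$ such that $pw$ is
admissible and $\int e^{-ix}S_{pw}\theta\neq0$. By (G2) we may therefore assume
that $\int e^{-ix}\theta\neq0$.

\emph{Step 2: removing everything else.} Let $b=(0,\sin x)$ and
$H=-\Delta+b\cdot\nabla$. Let $v_t$ be the admissible pulse that switches $b$ on
with $\chi b$, keeps it for a time $t$, and switches it off with $(1-\chi)b$.
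Under this drift the $y$-average of a solution obeys the heat equation, and the
space $\cH'$ of functions with zero $y$-average is invariant.

An eigenfunction $\Phi$ of $H$ in the complexification of $\cH'$ has rate
$\|\nabla\Phi\|^2/\|\Phi\|^2\geq1$. Equality would force
$\Phi=c_+e^{iy}+c_-e^{-iy}$, and no such non-zero function is an eigenfunction
of $H$. Since $e^{-H}$ is compact, its spectral radius on $\cH'$ is less than
$e^{-1}$. Consequently
\[
e^{t+2}S_{v_t}\theta\longrightarrow A\cos(x-a)\qquad\text{in }\cH
\quad\text{as }t\to\infty,
\]
for some $A\neq0$ and $a\in\R$. By Lemma~\ref{lem:entry} and (G1), the limit
lies in the open set $G(0)$. Hence $S_{v_t}\theta\in G(0)$ for large $t$, and
$\theta\in G(0)$ by (G2). \qed

\section{Lower bounds for almost every diffusivity}

We prove Theorem~\ref{thm:lower}. Here $d$ is arbitrary and $\kappa$ is complex,
with $a:=\re\kappa>0$. Let $\rho^\kappa$ be the complex-valued solution of
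\eqref{eq:ade} with datum $\rho_0=\cos x_1$. The energy identity gives
$\|\rho^\kappa(t)\|\leq\|\rho_0\|$. For each $t$, the map
$\kappa\mapsto\rho^\kappa(t)\in L^2$ is holomorphic, because it is the weak
limit of the uniformly bounded holomorphic Galerkin approximations.

\subsection{Large diffusivities}
Split $\rho^\kappa=p+q$, where $p$ has frequencies $|k|=1$ and $q$ has
frequencies $|k|^2\geq2$. The operator $v\cdot\nabla$ is skew-symmetric and
$\|v\cdot\nabla p\|\leq V\|p\|$. Therefore
\[
\frac12\frac{\dif}{\dif t}\|p\|^2\geq-a\|p\|^2-V\|p\|\|q\|,\qquad
\frac12\frac{\dif}{\dif t}\|q\|^2\leq-2a\|q\|^2+V\|p\|\|q\| .
\]
If $a\geq2V$, the quantity $D=\|p\|^2-\|q\|^2$ satisfies
\[
\tfrac12D'\geq-\tfrac{3a}2D+\tfrac a2\big(\|p\|^2+\|q\|^2\big)-2V\|p\|\|q\|
\geq-\tfrac{3a}2D .
\]
Since $D(0)=\|\rho_0\|^2$ and $D\leq\|\rho^\kappa\|^2$, we obtain
\begin{equation}\label{eq:cone}
\|\rho^\kappa(t)\|\geq e^{-3t\re\kappa/2}\|\rho_0\|\qquad
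\text{whenever }\re\kappa\geq2V .
\end{equation}
This contains part (1).

\subsection{Subharmonicity}
For $n\in\N$, the function
\[
f_n(\kappa):=\frac1n\log\frac{\|\rho^\kappa(n)\|}{\|\rho_0\|}
\]
is subharmonic and non-positive in the right half-plane. Let $0<\alpha<\beta$
with $\beta>2V$. The open upper half-disc with diameter $[\alpha,\beta]$
contains a point $\kappa_*$ with $\re\kappa_*\geq2V$. Let $\omega$ be the
harmonic measure of this half-disc at $\kappa_*$. By \eqref{eq:cone},
\[
\int_\alpha^\beta(-f_n)\,\dif\omega\leq-f_n(\kappa_*)\leq\tfrac32\re\kappa_* .
\]
Fatou's lemma shows that $\liminf_n(-f_n)<\infty$ at $\omega$-almost every point
of $(\alpha,\beta)$. On this interval $\omega$ has a positive density with
respect to Lebesgue measure. Letting $\alpha\to0$ and $\beta\to\infty$ proves
part (2). \qed

\appendix

\section{Shear building blocks}

The first family is obtained by prescribing the modulus of the eigenfunction and
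then solving for the shear.

\begin{lemma}\label{lem:branch}
There are absolute constants $r,M>0$ such that the following holds for every
sufficiently large $n$. There is a continuous family
$(U_s,\Psi_s,\lambda_s)\in\mathcal A_r\times L^2\times\R$, $s\in(0,1]$, such
that $U_s$ is not constant, $\|U_s\|_r\leq M$, the function $\Psi_s$ is a mode
of $H_{U_s}$ with eigenvalue $\lambda_s$, and
\[
\lim_{s\to0}\lambda_s>(n+1)^2+1+M,\qquad \lambda_1<n^2+1-M .
\]
\end{lemma}

\begin{proof}
Let $n\geq4$, $k=n-3$ and $m=\lceil3\sqrt n\,\rceil$. Then $m\geq6$ and
$m^2\leq49k$. For $s\in[0,1]$ and $\nu\in[\frac12,2]$ put
\[
g_{s,\nu}(y)=\nu+s^2\cos^2y-\frac sm(\sin y+\cos y),\qquad
J(s,\nu)=\frac1{2\pi}\int_0^{2\pi}\sqrt{g_{s,\nu}}\,\dif y .
\]
On $\R$ we have $g_{s,\nu}\geq\frac12-\frac{\sqrt2}6>\frac14$. The function $J$
is continuous and strictly increasing in $\nu$. Jensen's inequality gives
$J(s,\frac12)\leq1$, and clearly $J(s,2)>1$. Hence there is a unique
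$\nu(s)\in[\frac12,2]$ with $J(s,\nu(s))=1$. It is continuous in $s$, and
$\nu(0)=1$. By concavity of the square root,
\[
J(1,\tfrac35)\geq\tfrac12\Big(\sqrt{\tfrac35}+\sqrt{\tfrac85}\Big)-O(1/m).
\]
The right-hand side exceeds $1$ for large $n$, and then $\nu(1)\leq\frac35$.

Define
\begin{gather*}
\sigma=sm\cos y,\qquad h=m\sqrt{g_{s,\nu(s)}},\qquad
U_s=\frac{h'+2\sigma h-h}{k},\\
\psi_s(y)=\exp\int_0^y(\sigma+ih),\qquad\Psi_s=e^{ikx}\psi_s(y),\qquad
\lambda_s=k^2+m^2\nu(s).
\end{gather*}
Since $\int_0^{2\pi}(\sigma+ih)=2\pi im$, the function $\psi_s$ is periodic. By
construction $h^2=m^2\nu(s)+\sigma'+\sigma^2-\sigma$. Thus $z=\sigma+ih$
satisfies
\[
-z'-z^2+z+ikU_s
=\big(h^2-\sigma'-\sigma^2+\sigma\big)+i\big(kU_s-h'-2\sigma h+h\big)
=m^2\nu(s).
\]
This is \eqref{eq:mode} for $\psi_s$, with eigenvalue $\lambda_s$.

There is an absolute $r>0$ such that all the functions $g_{s,\nu}$ have real
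part at least $\frac18$, and are uniformly bounded, on $\{|\im y|<2r\}$. So
$|h|+|\sigma|\leq Cm$ on that strip. Cauchy's estimate then gives
$\|U_s\|_r\leq Cm^2/k\leq M$ with an absolute constant $M$. It also shows that
$s\mapsto U_s$ is continuous in $\mathcal A_r$.

If $U_s$ were constant, the operator in \eqref{eq:mode} would have simple
eigenvalues and eigenfunctions $e^{ijy}$ of constant modulus. Since
$|\psi_s|=e^{sm\sin y}$, this is impossible for $s>0$. Finally,
\[
\lim_{s\to0}\lambda_s=k^2+m^2\geq n^2+3n+9,\qquad
\lambda_1\leq k^2+\tfrac35m^2=n^2-\tfrac35n+O(\sqrt n),
\]
which gives both inequalities for large $n$.
\end{proof}

The second family consists of modes whose rate is almost unaffected by the
shear.

\begin{lemma}\label{lem:park}
Let $n\geq2M+1$. For $U\in\cU$ there is a mode
$\Phi_{n,U}=e^{ix}\phi_{n,U}(y)$ of $H_U$ whose rate lies within $M$ of $n^2+1$.
The mode and its eigenvalue depend continuously on $U$.
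\end{lemma}

\begin{proof}
The operator $A=-\partial_y^2+\partial_y$ on $L^2(\T)$ is normal, with simple
eigenvalues $a_j=j^2+ij$, $j\in\Z$. For $j\neq n$ we have
\[
|a_j-a_n|=|j-n|\,|j+n+i|\geq2n-1,
\]
because the two factors are at least $1$ and their sum is at least $2n$. On the
circle of radius $\varrho=n-\frac12>2M$ around $a_n$, the resolvent of $A$
therefore has norm at most $1/\varrho$.

Since $\|U\|_{L^\infty}\leq M$, this circle lies in the resolvent set of
$A+iU$. The associated Riesz projection $P_U$ is continuous in $U$, and
\[
\|P_U-P_0\|\leq\frac M{\varrho-M}<1 .
\]
So $P_U$ has rank one, and $\phi_{n,U}:=P_Ue^{iny}$ is a non-zero eigenfunction
of $A+iU$. It is continuous in $U$, and so is its eigenvalue. The spectrum of
$A+iU$ lies within $M$ of that of $A$. As the eigenvalue is inside the circle,
it lies within $M$ of $a_n$. The claim follows from \eqref{eq:mode} with $k=1$.
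\end{proof}

\end{document}
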